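\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\df}{def}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{prob}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\numberwithin{equation}{section}

\title{Generic vanishing of Koszul cohomology for curves in projective spaces of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $p$ there is an $r_0(p)$ such that a general curve with a general complete $g^r_d$, $r\ge r_0(p)$, has $K_{p,1}=0$ or $K_{p-1,2}=0$. There is no restriction on the genus, the degree or the speciality. For large $r$ this gives the exact range in which property $N_p$ holds. It also shows that, for each fixed order of syzygies, all but finitely many of Farkas' virtual Koszul divisors are actual divisors.
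\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a complete $g^r_d$ on a complex curve $X$ of genus $g$, and put $V=H^0(L)$. We write $K_{p,q}(X,L)$ for the middle cohomology of
$$\wedge^{p+1}V\otimes H^0(L^{q-1})\to\wedge^pV\otimes H^0(L^q)\to\wedge^{p-1}V\otimes H^0(L^{q+1}),$$
and $k_{p,q}$ for its dimension. Put $s=g-d+r\ge0$ and assume $\rho=g-(r+1)s\ge0$. A \emph{general pair} is a general point of the unique component of $\mathcal G^r_{g,d}$ dominating $\mathcal M_g$. Green asked for the Koszul cohomology of such a pair. For $1\le p<r$ the difference $k_{p,1}-k_{p-1,2}$ equals
\begin{equation}\label{b}
b=p\binom{r+1}{p+1}-d\binom{r-1}{p-1}+s\binom{r}{p-1}.
\end{equation}
Following Wang \cite{W}, we say that ${\bf GV}(p)^r_{g,d}$ holds if $\min\{k_{p,1},k_{p-1,2}\}=0$ for a general pair.

\begin{prob}\label{problem}
For which $(g,r,d)$ does ${\bf GV}(p)^r_{g,d}$ hold?
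\end{prob}

For $p=1$ it always holds. This is the Maximal Rank Conjecture for quadrics; see Jensen--Payne \cite{JP} and Larson \cite{L}. For higher syzygies there are counterexamples, for instance $r-g+1\le p\le r-\lfloor g/2\rfloor-2$ with $d\gg0$ \cite[\S2]{W}. Voisin \cite{V1,V2} settled the canonical case. Farkas--Kemeny \cite{FK} proved the generic secant conjecture, and Lee--Li--Park \cite{LLP} computed the whole Betti table for $d\ge3g-3$. These results concern a genus at most linear in $r$. For fixed $p$, however, $b$ changes sign near $g=r^2/(p+1)$. In that regime Ballico \cite{B} proved property $N_i$ for nonspecial pairs with, roughly, $g\le r^2/(2i+2)$. Farkas \cite{F1,F2} verified ${\bf GV}(2)^7_{16,21}$ and ${\bf GV}(3)^{10}_{22,30}$.

The main theorem of \cite{W} is an induction step. It says that ${\bf GV}(p)^r_{g,d}$ implies ${\bf GV}(p)^r_{g+1,d+1}$, provided that the kernel bundle $M_L$ satisfies
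$$h^0(\wedge^{r-p}M_L\otimes K_X)=h^0(\wedge^{r-p}M_L\otimes K_X(2u))$$
for a general $u\in X$. For large $r$ we remove both this hypothesis and the need for a starting case.

\begin{theorem}\label{main}
For every $p\ge1$ there is an integer $r_0(p)$ such that ${\bf GV}(p)^r_{g,d}$ holds for all $r\ge r_0(p)$ and all $g,d$ with $s\ge0$ and $\rho\ge0$. Equivalently, a general pair has
$$k_{p,1}=\max\{b,0\},\qquad k_{p-1,2}=\max\{-b,0\}.$$
\end{theorem}

The counterexamples above show that some lower bound on $r$ is needed. Our proof does not give an explicit $r_0(p)$.

\begin{corollary}\label{Np}
Fix $i\ge0$. For $r$ large in terms of $i$, a general pair satisfies $N_i$ if and only if
$$d\le\frac{r(r+1)}{i+2}+\frac{sr}{r-i}.$$
For nonspecial $L$ the condition reads $g\le r(r-i-1)/(i+2)$.
\end{corollary}

Take $r=2s+si+i$, $g=rs+s$ and $d=rs+r$. Farkas \cite[Theorem 1.1]{F2} computed the virtual class of the locus $\mathcal Z_{g,i}\subset\mathcal M_g$ of curves having a $g^r_d$ with $K_{i,2}\ne0$. He showed that for $s\ge2$ it gives a counterexample to the Slope Conjecture if $K_{i,2}=0$ for the general pair. He proved this vanishing for $i=0$, and for $s=2$, $i\le2$.

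\begin{corollary}\label{slope}
For each $i$ and all $s\gg0$, the general pair with these invariants has $K_{i,2}=0$. Hence $\overline{\mathcal Z}_{g,i}$ is a divisor on $\overline{\mathcal M}_g$ violating the Slope Conjecture.
\end{corollary}

Our central fiber is a rational normal curve carrying many curves of bounded degree, which are joined to each other by lines. Its linear syzygies form the kernel of a matrix depending on the ends of these lines. The degree of the matrix in one end is a sum of three nonnegative terms, which measure the variation of the kernel, the variation of the cokernel, and the degeneracy divisor. We show by induction that one term takes the whole degree. So either the kernel or the cokernel is independent of the ends, and a direct computation shows that it is then zero.

As in \cite{W}, the most degenerate curves we use need not have the expected syzygies. The degenerations belong to the m\'ethode d'Horace, whose asymptotic form is due to Hirschowitz--Simpson \cite{HS} and Alexander--Hirschowitz \cite{AH}. In those works the ambient space is fixed and the degree grows.

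Section 2 recalls basic facts and states the multilinear algebra we need. Section 3 constructs the central fiber, and Section 4 proves two vanishing statements for it. Section 5 contains the degree argument. In Section 6 we smooth the central fiber and prove the results above. The Appendix proves the statements of multilinear algebra.

\section{Koszul cohomology of general curves}

Since the case $p=1$ is known, we fix $p\ge2$ and put $n=p+1$ and $N=r+1$. Setting $\theta=N(N-1)/n+s-d$, we have
\begin{equation}\label{theta}
b=\frac1{p-1}\binom{N-2}{p-2}\bigl(\theta(N-p)+(p-1)s\bigr),\qquad \rho=d-(N-1)(s+1).
\end{equation}
Let $X$ be a connected nodal curve with $h^0(L)=N$, $h^1(L)=s$ and $H^1(L^i)=0$ for $i\ge2$. Its \emph{Koszul complex} will mean the complex with $\wedge^{n-i}V\otimes H^0(L^i)$ in degree $i$. The Euler characteristic of this complex is $-b$. For a general pair its cohomology lies in degrees $1$ and $2$ \cite[Proposition 2.1]{W}.

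Call $(X,L)$ a \emph{limit pair} if it is a specialization of general pairs with the same $N$. By semicontinuity, it suffices to find a limit pair with $k_{p,1}=\max\{b,0\}$.

Let $U=V^\vee$. We represent points by vectors of $U$ and write $\iota$ for contraction. A class in $K_{p,1}$ is a linear map $F:U\to\wedge^pV$ with $\iota_xF(x)=0$ for $x\in X$, modulo the maps $x\mapsto\iota_xG$ with $G\in\wedge^nV$. The class is determined by the map
$$\Sym^2U\to\wedge^{p-1}V,\qquad xy\mapsto F(xy):=\iota_yF(x)+\iota_xF(y).$$
Attaching the line $\ell$ through $x,y\in X$ imposes the condition $F(xy)=0$. Here $F(xy)$ lies in $\wedge^{p-1}V_\ell$, where $V_\ell\subset V$ consists of the forms vanishing on $\ell$.

Suppose that $U=\bigoplus_{a\in A}U_a$, with dual spaces $V_a$, and that $F$ kills every $\Sym^2U_a$. Suppose also that $F$ has degree $j_a\ge1$ in $V_a$. By exactness of the Koszul complex of $V_a$, we have $F(x)=\iota_xG_a$ for $x\in U_a$, with a unique
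$$G_a\in H:=\bigotimes_{c\in A}\wedge^{j_c}V_c.$$
The class of $F$ is zero exactly when all the $G_a$ are equal. Call a pair $(u,v)\in U_a\times U_c$, $a\ne c$, an \emph{edge} between the \emph{vertices} $a$ and $c$. Then $F(uv)=\iota_v\iota_u(G_a-G_c)$.

For arbitrary \emph{weights} $j_a\ge1$ and any list of edges, we therefore define the \emph{edge map} on $H^A/H$ by
$$\Phi\bigl((G_a)\bigr)=\bigl(\iota_v\iota_u(G_a-G_c)\bigr)_{(u,v)}.$$
If all weights are $1$ we call $\Phi$ the \emph{tensor map}. The component of its target belonging to an edge between $a$ and $c$ is then $\bigotimes_{c'\ne a,c}V_{c'}$.

\begin{prop}\label{linear}
There are integers $D>D^-\ge5p$ and $\kappa\ge2$, with $D$ divisible by $6\cdot n!$, such that the following hold with $m=2D^2/n$.
\begin{enumerate}
\item[(a)] Let all weights be $1$, $|A|\le n$ and $\dim U_a\in\{D^-,D\}$. Join each pair of vertices by at most $m$ general edges. If $|A|<n$, or if some pair has no edge, then $\Phi$ is surjective.
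\item[(b)] Let $\sum j_a=n$ and $\dim U_a=D$. Join each pair by $m$ general edges. Then $\Phi$ is injective.
\item[(c)] In (b), replace one space $U_0$ by a direct sum of any number of spaces of dimension $\kappa D+1$, each joined to each other vertex by $\kappa m$ general edges. If some weight exceeds $1$, then $\Phi$ is injective. Otherwise $\Phi$ is injective on $\{G_0=G_a\}$ for each $a\ne0$.
\item[(d)] In (b) with all weights $1$, replace one space $U_e$ by a space of dimension $\kappa D$, joined to each other vertex by $\kappa m$ edges. Then $\Phi$ is square. Its determinant does not vanish identically when two edges at one vertex are given the same vector there. Fix $a\ne e$, and fix general values for the edges not joining $a$ and $e$. Then $\det\Phi$ is an irreducible polynomial in the remaining vectors.
\end{enumerate}
\end{prop}

The proof is in the Appendix.

\section{The central fiber}

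Put $q=4D/(3n)$, $\mu=3D/2$ and $\gamma=2p\kappa\mu$, so that $q\mu=m$. Choose $w\gg\gamma$, and then $h\gg w$. These constants depend only on $p$.

\subsection*{Carriers}
A \emph{carrier} is a general nodal curve $C=Y\cup R$, with $Y$ of genus $h$ and $R=\PP^1$, together with a line bundle $L$ of degree $w-1$ on $R$. There are two kinds.
\begin{itemize}
\item For a \emph{special} carrier, $Y\cap R$ has $w+1$ points and $L=\omega_C$. Thus $h^1(L)=1$.
\item For an \emph{ordinary} carrier, $Y\cap R$ has $w$ points and $L$ is general of degree $4h$ on $Y$. Thus $h^1(L)=0$.
\end{itemize}
In both cases $H^0(C,L)=H^0(Y,L)$. We also fix a general set $O\subset Y$ of $h^0(L)$ points, so that $H^0(L)\cong L|_O$. Gluing $C$ to another curve along $O$ does not change the space of sections of that curve.

\begin{lemma}\label{carrier}
Let $D^-\le D'\le2\kappa D$. Choose $D'$ points of $O$, called the \emph{teeth}. Let $\Gamma$ be the rest of $O$, and put $L'=L(-\Gamma)$.
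\begin{enumerate}
\item[(a)] The basis of $H^0(L')$ dual to general trivializations at the teeth restricts to a general $D'$-tuple in $H^0(\OO_R(w-1))$.
\item[(b)] If $J$ consists of the teeth and at most $p$ points of $\Gamma$, then the image of $Y$ under $|L'(J)|$ lies on no quadric. In particular the same holds for $|L'|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|\Gamma|\ge h+p$, the bundles $L'|_Y$ and $L'(J)|_Y$ are general, independently of the nodes and the teeth. They have a bounded number of sections. So (b) follows from the maximal rank theorem for quadrics.

By \cite{ALY}, a general nonspecial curve of degree $d$ and genus $h>2$ in $\PP^k$ passes through $\lfloor((k+1)d-(k-3)(h-1))/(k-1)\rfloor$ general points. Hence the nodes and teeth map to general points of $\PP^{D'-1}$.

The restriction to $R$ is determined by the vectors that the gluing assigns to the nodes. For an ordinary carrier these are $w$ general vectors. For a special carrier they are the residues, which sum to zero. By the residue theorem, sections of $K_Y(Y\cap R)\otimes L'^{-1}$ correspond to linear relations among the images of the nodes, and $\Gamma$ is the divisor of a general such section. So the residues are $w+1$ general vectors with sum zero. This proves (a).
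\end{proof}

Suppose that a carrier is glued along $O$ to a rational normal curve $B$. Let the gluing scalars at $\Gamma$ tend to zero. Then (a) gives:
\begin{equation}\label{flex}
\parbox{0.85\textwidth}{The vectors of any $\gamma$ given points of $R$ can be specialized to arbitrary vectors in the span of any $D'$ points of $B$.}
\end{equation}

\subsection*{The curves $X(t)$}
Fix $\theta$, integers $N_0,s_0\ge0$, a sign $\epsilon$, and a nonempty set $\Sigma\subset\{0,\dots,D/n\}$. Assume that
\begin{equation}\label{data}
\begin{gathered}
s_0\le N_0/n+1,\qquad N_0(N_0-1)/n-\theta\in\mathbb Z,\\
\epsilon\bigl(\theta(N_0-p)+(p-1)s_0\bigr)\ge0,\qquad
\epsilon\bigl(\theta D+(p-1)\sigma\bigr)\ge0\quad(\sigma\in\Sigma),
\end{gathered}
\end{equation}
and that $N_0$ is large in terms of $p$ and $\theta$.

A \emph{unit of type $\sigma$} is a list of $q$ carriers, of which exactly the first $\sigma$ are special. Let $d_\sigma$ be their total degree. For $t\in\mathbb N^\Sigma$, start from a rational normal curve $B$ of degree $N-1$, where $N=N_0+D|t|$. Form $X^0(t)$ by attaching the following at general points of $B$, with general gluings:
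\begin{itemize}
\item $u_0=\lceil s_0/q\rceil$ \emph{exceptional} units, whose types add up to $s_0$;
\item for each $\sigma\in\Sigma$, $t_\sigma$ \emph{regular} units of type $\sigma$, each accompanied by
$$c_\sigma=2D(N_0-Du_0)/n+D(D-1)/n+\sigma-D-d_\sigma$$
secant lines of $B$;
\item a further number $c_*$ of secant lines, independent of $t$.
\end{itemize}
For any two units and each $i\le q$, join the curves $R$ of their $i$-th carriers by $\mu$ \emph{cross lines}. The result is $X(t)$.

The curve $X(t)$ has $h^0=N$ and $h^1=s=s_0+\sum\sigma t_\sigma$. The choice of $c_\sigma$ makes $N(N-1)/n+s-d$ independent of $t$, and we choose $c_*$ so that it equals $\theta$. The numbers $c_\sigma$ and $c_*$ are nonnegative. Indeed $Du_0\le3N_0/4+O(1)$, and the rest of $X(0)$ has degree at most $9N_0^2/(16n)+O(N_0)$.

We also allow ourselves to declare finitely many regular units exceptional. This only shifts $t$. The notation $t\gg0$ means that all $t_\sigma$ are large.

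\subsection*{Outer pieces}
Degenerate $B$ to $B'\cup T$, where the \emph{tail} $T$ has degree $D'$. Let $D'$ teeth of each of some carriers, and one end of each of some secant lines, move to $T$. We call this \emph{pulling out} those curves, and we rename $B'$ as $B$. Either $D^-\le D'\le2\kappa D$, or $D'=1$ and no carrier is pulled out.

The union $Z$ of $T$ with those curves is an \emph{outer piece}. It meets $B$ in a finite set $\Gamma$, and $V_Z=H^0(Z,L(-\Gamma))$ has dimension $D'$. A cross line between two outer pieces defines an edge between the spaces $V_Z^\vee$. Carriers, units and secant lines attached only to $B$ are called \emph{inner}.

For a list $S$ of regular units, let $X(t,S)$ be the curve with inner units as in $X(t)$, and with the additional units of $S$ pulled out, each on its own tail of degree $D$. All cross lines are present.

\subsection*{Blocks}
Let $X$ be a curve of this kind, let $X^0$ be $X$ without its cross lines, and let $Z_a$, $a\in S$, be some of its outer pieces. Write $V_a=V_{Z_a}$. For $S'\subset S$, obtain $X_{S'}$ by deleting the pieces in $S\setminus S'$ and the cross lines meeting them. The \emph{block} of a space attached to $X$ is the common kernel of its restrictions to the $X_{S\setminus a}$. We denote it by $[S]$.

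Sections extend over outer pieces. So for $i\ge1$ there are splittings, compatible with restriction,
$$H^0(X^0_{S'},L^i)=H^0(X^0_\emptyset,L^i)\oplus\bigoplus_{a\in S'}H^0(Z_a,L^i(-\Gamma_a)).$$
Each term of the Koszul complex is thus a direct sum indexed by the subsets of $S$. Its block is the summand indexed by $S$, which is zero if $|S|>n$.

Call $(X,S)$ \emph{acyclic} if the block of the Koszul complex of $X^0$ is exact in degrees $\ge2$. Its only cohomology is then $E=K_{p,1}(X^0)[S]$. Acyclicity is an open condition, and the spaces $E$ form a vector bundle where it holds. The cross lines $\ell=\overline{xy}$ give a map
$$\phi(X,S):E\to\FF=\bigoplus_\ell\FF_\ell,\qquad F\mapsto(F(xy))_\ell.$$
Here $\FF_\ell$ is the block of $\wedge^{p-1}V_\ell\otimes L_x\otimes L_y$ with respect to the pieces of $S$ not meeting $\ell$.

Let $e\notin S$ be another outer piece. The splittings give an exact sequence of block complexes. If $(X,S\cup e)$ and $(X\setminus e,S)$ are acyclic, then so is $(X,S)$, and we get an exact sequence of maps
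\begin{equation}\label{ext}
0\to\phi(X,S\cup e)\to\phi(X,S)\to\phi(X\setminus e,S)\to0.
\end{equation}

Write $\phi(t,S)=\phi(X(t,S),S)$. In the acyclic case, $\dim E-\operatorname{rk}\FF$ is the iterated difference $\sum_{S'}(-1)^{|S\setminus S'|}b(X_{S'})$. By (\ref{theta}), (\ref{data}) and the Leibniz rule for differences,
\begin{equation}\label{sign}
\epsilon\,(\dim E-\operatorname{rk}\FF)\ge0\quad\text{for }\phi(t,S).
\end{equation}

\section{Koszul cohomology of the central fiber}

Let $(Z,\Gamma)$ be a general outer piece, or a single carrier with $\Gamma$ as in Lemma \ref{carrier}. Put $W=H^0(Z,L)$ and $L'=L(-\Gamma)$. Let $M'\subset M$ be the kernel bundles of $L'$ and $L$, and put $\NN_j=M'\wedge(\wedge^{j-1}M)\subset\wedge^jM$.

\begin{lemma}\label{piece}
Let $0\le j\le p$.
\begin{enumerate}
\item[(a)] The complex $\wedge^{j+1-i}W\otimes H^0(Z,L^i)$, $i\ge1$, is exact in degrees $i\ge2$. So is the kernel of its restriction to the corresponding complex of $\Gamma$.
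\item[(b)] Let $\Theta$ consist of at most $\gamma$ points on each curve $R\subset Z$. Global sections of $\wedge^jM\otimes L$, and of $\NN_j\otimes L$, take arbitrary values on $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\sigma$ be the number of special carriers in $Z$. Then $h^1(L)=h^1(L')=\sigma$ and $\dim W=D'+|\Gamma|$. We use the sequence of Green and Lazarsfeld \cite{GL},
$$0\to M'\to M\to\bigoplus_{o\in\Gamma}\OO(-o)\to0.$$
It filters $\wedge^jM$ by the sheaves $(\wedge^iM')(-I)$, where $I\subset\Gamma$ and $|I|=j-i$. Those with $i\ge1$ filter $\NN_j$. We claim that
\begin{equation}\label{bound}
h^1\bigl(\wedge^iM'\otimes L(-I)\otimes\mathcal I_\Theta\bigr)\le\sigma\binom{D'}i .
\end{equation}
Restrict to $T$ and the curves $R$. The kernel lives on the lines and the curves $Y$, twisted down by their nodes.

The bundle $M'$ is $\OO(-1)^{D'-1}$ on $T$ and trivial on a line. On $R$ it is balanced, by Lemma \ref{carrier}(a). Since $w\gg\gamma$, none of these components contributes to $H^1$. On an ordinary $Y$, the bundle $\wedge^iM'\otimes L'$ is globally generated and the remaining twist has degree $>2h$. So again $H^1=0$.

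On a special $Y$ we get $\wedge^iM'\otimes K_Y(-J)$, with $J$ as in Lemma \ref{carrier}(b). Its $H^1$ is dual to $H^0(\wedge^cM'\otimes L'(J))$, where $c=D'-1-i$. As there are no quadrics, this space is
$$\bigl(\wedge^cH^0(L')\otimes H^0(L'(J))\bigr)\cap\wedge^{c+1}H^0(L'(J))=\wedge^{c+1}H^0(L').$$
This proves (\ref{bound}). The argument used for an ordinary $Y$ also shows that $\wedge^iM'\otimes L^k(-I)$ and $L^k(-\Gamma)$ have no $H^1$ on $Z$ for $k\ge2$.

The bounds (\ref{bound}) add up to $\sigma\dim\wedge^jW$. On the other hand, $H^1(\wedge^jM\otimes L)$ maps onto $\wedge^jW\otimes H^1(L)$, because $H^1(\wedge^{j-1}M\otimes L^2)=0$. So the summed bounds are attained already for $\Theta=\emptyset$, both for $\wedge^jM$ and for $\NN_j$. Imposing $\Theta$ therefore does not increase $h^1$, which is (b).

Let $\mathcal E_j$ be the kernel of $\wedge^jM\otimes L\to\wedge^jH^0(L|_\Gamma)\otimes L|_\Gamma$. It is an extension of $\binom{|\Gamma|}j$ copies of $L'$ by $\NN_j\otimes L$. Hence $h^1(\mathcal E_j)\le\sigma\dim\wedge^jW$.

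The kernel complex in (a) consists of the global sections of a resolution $\mathcal E_j\to\mathcal K^1\to\mathcal K^2\to\cdots$. Here $\mathcal K^i$ is a sum of copies of $L^i$ and $L^i(-\Gamma)$, and its sheaf of cycles is $\mathcal E_{j+1-i}\otimes L^{i-1}$. For $i\ge2$ the cycles have no $H^1$. This gives exactness in degrees $\ge3$, and shows that $H^1(\mathcal E_j)\to H^1(\mathcal K^1)$ is onto. By dimension this map is injective, which is exactness in degree $2$. Finally, the complex of $\Gamma$ is exact in degrees $\ge2$, so (a) follows.
\end{proof}

\begin{prop}\label{local}
Let $X^0$ consist of $B$, general outer pieces $Z_a$, $a\in S$, and general inner carriers and secant lines. Assume that $\deg B$ exceeds the number of attaching points on $B$ by at least $n$. Add cross lines between different pieces, with ends on curves $R$ or on tails of degree one, and with at most $\mu$ lines from each $R$ to each other piece. Then $(X,S)$ is acyclic.

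Assume that the ends are general, except that the outer end of a line with an inner end may be arbitrary. If the tensor map of every $A\subset S$ is surjective, then $\phi(X,S)$ is surjective.
\end{prop}

\begin{proof}
Count each inner carrier or secant line as a piece. Let $\Gamma\subset B$ be the set of all attaching points. Restriction to the disjoint union of the pieces is onto, with kernel $\bigoplus_{i\ge1}H^0(B,L^i(-\Gamma))$. When an outer piece is deleted, we keep its attaching points in this union. The spaces $V_a$ act trivially on the kernel, and the kernel bundle of $B$ is a sum of copies of $\OO(-1)$. So the block complex of the kernel is exact in degrees $\ge2$. We may therefore replace $X^0$ by the union of the pieces.

Write $V=V'\oplus\bigoplus_cW_c$, where $V'=H^0(B,L(-\Gamma))$ and $W_c$ is the space of sections on the piece $c$. Let $\Lambda_c$ be $\wedge^\bullet W_c$ if $c$ is inner, and the ideal of $V_c$ in $\wedge^\bullet W_c$ if $c$ is outer. In degrees $\ge1$ the block complex is the part of total degree $n$ in
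$$\bigoplus_aA_a\otimes\bigotimes_{c\ne a}\Lambda_c\otimes\wedge^\bullet V'.$$
Here $A_a$ is the sum of the first complexes of Lemma \ref{piece}(a) if $a$ is inner, and of the kernel complexes if $a$ is outer. For an inner line these are exact in degrees $\ge2$ trivially. This proves acyclicity.

Let $\ell$ join $x$ on $a$ to $y$ on $c$. Then $\FF_\ell$ is the part of degree $p-1$ in
$$\wedge^\bullet M_x\otimes\wedge^\bullet M_y\otimes\bigotimes_{c'\ne a,c}\Lambda_{c'}\otimes\wedge^\bullet V'.$$
A cycle $F_a$ in the $a$-th summand maps to $\iota_yF_a(x)$, and $\iota_y:\Lambda_c\to\wedge^\bullet M_y$ is onto. A multihomogeneous $F_a$ involves at most $p$ other pieces, so it is seen by at most $\gamma$ ends on each $R$.

Now apply Lemma \ref{piece}(b). If $a$ is inner, the image of $\phi$ contains the whole summand $\FF_\ell$, and we may discard $\ell$. If both ends are outer, the image contains the part of $\FF_\ell$ in the ideal generated by $M'_x$ and $M'_y$.

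It remains to reach the quotient by these parts. Split $W_c=V_c\oplus H^0(L|_{\Gamma_c})$ for $c\in S$. The quotient replaces $M_x$ and $M_y$ by $H^0(L|_{\Gamma_a})$ and $H^0(L|_{\Gamma_c})$. Use the cycles $F_a(x)=\iota_xG_a$, with $G_a\in\bigotimes_c\Lambda_c\otimes\wedge^\bullet V'$, and grade them by their degrees $i_c\ge1$ in the $V_c$. In the quotient, the line $\ell$ sees only the degrees with $i_a=i_c=1$. The resulting map is a direct sum of copies of the tensor maps of the sets $\{c:i_c=1\}$. Hence it is onto.
\end{proof}

For the rest of this section and the next, consider $X(t,S)$ with $|S|\le p$. If $S\ne\emptyset$, fix $a\in S$. We define the \emph{moving lines} as follows.
\begin{itemize}
\item If $|S|<p$, they are the cross lines between two regular inner units.
\item If $|S|=p$, they are the cross lines between $a$ and a regular inner unit.
\end{itemize}
In the second case, lines between inner units have $\FF_\ell=0$, and we ignore them. We also allow any set of \emph{marked ends}. These are outer ends of cross lines whose other end lies on an exceptional unit.

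\begin{corollary}\label{onto}
Let $t\gg0$. Then $(X(t,S),S)$ is acyclic. For general unmarked ends and all positions of the marked ends, $\phi(t,S)$ becomes surjective when the moving lines are deleted.
\end{corollary}

\begin{proof}
Pull out every regular inner unit on a tail of degree $D^-$. The degree of $B$ becomes $N_0-1+(D-D^-)|t|$, which is large. By (\ref{ext}) it suffices to treat the blocks for $S\cup S'$, where $S'$ is a set of these units, $|S\cup S'|\le n$, and the other regular units are deleted.

Each such curve has a bounded number of attaching points. Its edges are general by Lemma \ref{carrier}(a). Among any $n$ of its outer pieces, two have no edge between them. So Propositions \ref{linear}(a) and \ref{local} apply. The conclusion is an open condition, because the marked ends range over a complete variety.
\end{proof}

Let $U_B$ and $U_R$ denote the spans of $B$ and $R$ in $U$.

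\begin{prop}\label{into}
Let $t\gg0$, and let the unmarked ends be general. Suppose that $F\in\Ker\phi(t,S)$ kills $\Sym^2U_B$. If $|S|=p$, suppose also that $F$ kills $U_B\cdot U_R$ for some $R\subset Z_a$. Then $F=0$.
\end{prop}

\begin{proof}
Write $U=U_B\oplus\bigoplus_{c\in S}U_c$, with $U_c\cong V_c^\vee$ inside the span of $Z_c$. Suppose $F\ne0$, and take its component of highest degree in $U_B^\vee$. Whenever $F$ kills $f\in\Sym^2U$, this component kills the part of $f$ of lowest degree in $U_B$. So it kills $\Sym^2U_B$ and the edges defined by the cross lines. It kills each $\Sym^2U_c$ by Lemma \ref{carrier}(b). If $|S|=p$, it also kills $U_B\cdot U_a$.

These conditions are multihomogeneous. We thus obtain a nonzero element in the kernel of an edge map, with weight $j_0\ge0$ at $U_0=U_B$. The weights $j_c$ are at least $1$ because $F$ lies in the block. If $j_0=0$, this contradicts Proposition \ref{linear}(b).

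Let $j_0\ge1$. Arrange the regular inner units in groups of $\kappa$. By (\ref{flex}), we can specialize the ends of the lines from one group to $S$ to general vectors in the span of $\kappa D+1$ points of $B$. Since $(\kappa D+1)\lfloor|t|/\kappa\rfloor\ge\dim U_B$, these spans can be chosen to generate $U_B$. Pull the solution back to their direct sum.

The system is graded by the degrees in the summands. Each degree involves at most $\gamma$ ends on any $R$, and these are general by Lemma \ref{carrier}(a). If all weights are $1$, then $|S|=p$ and $G_0=G_a$. In every case we contradict Proposition \ref{linear}(c).
\end{proof}

\section{The study of degeneracy divisors}

Let $P$ be a product of projective lines. Let $\phi:E\otimes\OO_P\to\FF$ be a map to a globally generated bundle. Its \emph{degeneracy divisor} $\Delta(\phi)$ is the greatest common divisor of the minors whose size is the generic rank. A divisor \emph{involves} a coordinate $x$ if it has positive degree in $x$.

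Restrict $\phi$ to a general line in the $x$-direction. Let $\alpha_x$ be the degree of the image, $\delta_x$ the length of the torsion of the cokernel, and $\beta_x$ the degree of the cokernel modulo torsion. These numbers are nonnegative, $\delta_x=\deg_x\Delta(\phi)$, and
$$\alpha_x+\delta_x+\beta_x=\deg_x\FF.$$
We call one of them \emph{full} if it equals $\deg_x\FF$. Below, kernels and cokernels are taken at a general point unless stated otherwise.

\begin{lemma}\label{degree}
Let $\phi$ specialize to $\phi_0$ with the same generic rank, and let $0\to\phi_1\to\phi_0\to\phi_2\to0$ be exact. Let $\Xi$ be a set of coordinates, with $\deg_x\FF>0$ for $x\in\Xi$, such that $\phi_2$ is pulled back from the other factors. Assume the following.
\begin{enumerate}
\item $\phi_1$ has maximal rank. If it is injective, then $\dim\Ker\phi_0=\dim\Ker\phi_2$.
\item If $\phi_1$ is not square, no component of $\Delta(\phi_1)$ involves a coordinate in $\Xi$. If it is square, exactly one component $\Delta_1$ does, and it has multiplicity one.
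\end{enumerate}
Then one of $\alpha,\beta,\delta$ is full for $\phi$ at every $x\in\Xi$. If it is $\delta$, then exactly one component of $\Delta(\phi)$ involves coordinates in $\Xi$. This component has multiplicity one, and it involves every coordinate that $\Delta_1$ does.
\end{lemma}

\begin{proof}
Let $k$ be the generic rank. Then $\wedge^k\phi$ is the product of an equation of $\Delta(\phi)$, the Pl\"ucker vector of the row space, and the Pl\"ucker vector of the saturated image. The last two have no zeros in codimension one. After a finite base change we can specialize each of these vectors, and each component of $\Delta(\phi)$. The vectors may acquire divisors of zeros $A$ and $A'$. We get
\begin{equation}\label{limit}
\begin{gathered}
\Delta(\phi_0)=\lim\Delta(\phi)+A+A',\\
\alpha_x(\phi)=\alpha_x(\phi_0)+\deg_xA,\qquad
\beta_x(\phi)=\beta_x(\phi_0)+\deg_xA'.
\end{gathered}
\end{equation}

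Work on a general $x$-line with $x\in\Xi$, where $\phi_2$ is constant. Suppose that $\phi_1$ is not square. It then has constant rank along the line. If it is surjective, the cokernel of $\phi_0$ is trivial, so $\alpha$ is full. If it is injective, the kernel of $\phi_0$ maps isomorphically to that of $\phi_2$ at every point, so $\beta$ is full. By (\ref{limit}) the same holds for $\phi$.

Suppose that $\phi_1$ is square. Then $\beta_x(\phi_0)=0$, and the torsion of the cokernel of $\phi_0$ is a quotient of the cokernel of $\phi_1$. So the part of $\Delta(\phi_0)$ involving $\Xi$ is $0$ or $\Delta_1$. In the first case $\alpha$ is full. In the second case $\Delta_1$ has full degree in each $x\in\Xi$. By (\ref{limit}) it lies in exactly one of $A$, $A'$, or the limit of a single component of $\Delta(\phi)$.
\end{proof}

Now let the ends of cross lines vary on their curves $R$. For $t\gg0$ the spans of two carriers joined by a cross line are independent. When one end of $\ell$ varies, $V_\ell$ is therefore the sum of $\OO(-1)^{w-1}$ and a trivial bundle. So $\FF_\ell$ is a vector bundle, and it is ample in that direction. For an end $x$ of $\ell$ we obtain two facts.
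\begin{enumerate}
\item[(A)] If $\alpha_x=0$, the kernel of $\phi$ does not depend on $x$.
\item[(B)] We have $\beta_x=0$ if and only if $\FF_\ell$ maps to zero in $\Coker\phi$.
\end{enumerate}
Indeed, a globally generated bundle of degree zero is trivial, and an ample bundle has no nonzero map to it. Conversely, if $\FF_\ell$ maps to zero, the cokernel is that of a constant matrix.

The next lemma starts the induction.

\begin{lemma}\label{top}
Let $|S|=p$. Pull out $\kappa$ regular inner units on a single tail of degree $\kappa D$, forming a piece $e$. The block for $S\cup e$ is acyclic, and its map is square. On the product $P_1$ of the curves $R$ indexed by the ends of the lines from $a$ to $e$, its determinant defines a reduced irreducible divisor.
\end{lemma}

\begin{proof}
There are $n$ pieces. So the block complex is $H\to H^n$, with $H=\bigotimes V_c$, and the map is the tensor map of Proposition \ref{linear}(d). The edges are values of a general tuple $f=(f_R)$ of vector-valued polynomials of degree $w-1$, by Lemma \ref{carrier}(a).

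Fix the other ends, and general values of $f$ there. Then $f$ ranges over an affine space $\mathbb A$. Let $P^\circ\subset P_1$ be the set where all ends on each $R$ are distinct. By Proposition \ref{linear}(d), the divisor has no component outside $P^\circ$.

The values of $f_R$ at $2\gamma$ distinct points are independent. Thus evaluation on $\mathbb A\times P^\circ$ is smooth with irreducible fibers, and so is evaluation on pairs of disjoint tuples. Hence the divisor $\mathcal D\subset\mathbb A\times P^\circ$ is integral, and so is the open set of disjoint pairs in $\mathcal D\times_{\mathbb A}\mathcal D$.

The components of the geometric generic fiber of $\mathcal D\to\mathbb A$ are conjugate, so each involves every coordinate. Disjoint pairs are therefore dense in the product of any two of them. As in the usual proof of Bertini's theorem, it follows that there is only one component. It is reduced because we are in characteristic zero.
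\end{proof}

\begin{prop}\label{key}
Let $|S|\le p$. Let $P$ be the product of the curves $R$ indexed by the ends of the cross lines that join two units among $a$ and the regular inner units. Let $t\gg0$, and let $X^0$ and the other unmarked ends be general. For every position of the marked ends the following hold.
\begin{enumerate}
\item[(i)] $\phi(t,S)$ has maximal rank at a general point of $P$.
\item[(ii)] Let $S\ne\emptyset$. If $\phi(t,S)$ is not square, no component of its degeneracy divisor on $P$ involves an end on $a$. If it is square, exactly one component does. This component has multiplicity one, and it involves an end on every regular inner unit.
\end{enumerate}
\end{prop}

\begin{proof}
We use descending induction on $|S|$, for all choices of exceptional units, of $a$, and of marked ends. Let $P'$ be the product indexed by the ends of the moving lines. Until Step 4 we work on $P'$, and we treat all other unmarked ends as general parameters. The marked ends are chosen after these parameters.

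\emph{Step 1. The defect stabilizes.} Let $\df(t)$ be the maximum, over all positions of the marked ends, of $\dim\Coker\phi(t,S)$ if $\epsilon=1$, and of $\dim\Ker\phi(t,S)$ if $\epsilon=-1$.

If $|S|=p$, pull out any $\kappa$ regular inner units as in Lemma \ref{top}. Let $\Xi$ consist of both ends of their moving lines. If $|S|<p$, pull out any one regular inner unit $e$ on a tail of degree $D$. Let $\Xi$ consist of the ends of moving lines that lie on $e$. In both cases any position of the marked ends has a limit.

By (\ref{ext}), the limit $\phi_0$ of $\phi=\phi(t,S)$ is an extension of $\phi_2=\phi(t',S)$ by the map $\phi_1$ of the block $S\cup e$. Here $t'$ counts the remaining regular inner units. The map $\phi_1$ has maximal rank and satisfies hypothesis (2) of Lemma \ref{degree}. For $|S|=p$ this is Lemma \ref{top}. For $|S|<p$ it is the induction hypothesis, with $e$ in the role of $a$.

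By (\ref{sign}), $\phi_1$ is surjective if $\epsilon=1$ and injective if $\epsilon=-1$. Hence $\df(t)\le\df(t')$. Since $\df$ takes values in $\mathbb N$, equality holds for $t\gg0$ and all choices of the units. For such $t$, choose the marked ends so that $\df(t)$ is attained. Then $\phi$, $\phi_0$ and $\phi_2$ have the same defect. So Lemma \ref{degree} applies to every set $\Xi$ as above.

\emph{Step 2. Each of $\alpha$ and $\beta$ is either full at all coordinates of $P'$ or zero at all of them.} If $|S|=p$, any two coordinates lie in a common $\Xi$, and there is nothing to prove.

Let $|S|<p$. The assertion holds for the ends on any one unit. Any two units are joined by a moving line, so the assertion for $\beta$ follows from (B).

Suppose that $\alpha$ vanishes at the ends on $e$. By (A), the kernel kills $U_R\cdot y$ for every $R$ in $e$ and every far end $y$ of a moving line at $R$. There are $\mu(|t|-1)\ge\dim U_B$ such ends, and they span $U_B$ by (\ref{flex}). So the kernel is unchanged if we replace the conditions of the moving lines at $e$ by the conditions $F(U_R\cdot U_B)=0$. Hence it does not depend on the far ends. Thus $\alpha$ vanishes at some end on each unit, and therefore everywhere.

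\emph{Step 3. Maximal rank.} If $\beta$ is zero everywhere, then $\Coker\phi=0$ by (B) and Corollary \ref{onto}.

If $\alpha$ is zero everywhere, the kernel kills $U_R\cdot U_{R'}$ for all $R,R'$ joined by a moving line. For $|S|<p$ it therefore kills $\Sym^2U_B$. For $|S|=p$ it kills $U_B\cdot U_R$ for $R\subset Z_a$, and it kills $\Sym^2U_B$ because it lies in the block. So $\Ker\phi=0$ by Proposition \ref{into}.

As $\alpha$ and $\beta$ cannot both be full, $\phi$ has maximal rank. By (\ref{sign}) we get
\begin{equation}\label{zero}
\df(t)=0\quad\text{for }t\gg0.
\end{equation}
This proves (i). It also shows that Steps 1--3 apply to every position of the marked ends.

\emph{Step 4. The divisor.} If $\phi$ is not square, Step 3 shows that $\alpha$ or $\beta$ is full everywhere. So no component of $\Delta(\phi)$ involves a coordinate of $P'$.

If $\phi$ is square, $\delta$ is full. Lemma \ref{degree} gives one component for each $\Xi$, of multiplicity one. These components coincide. For $|S|=p$ this is because the sets $\Xi$ overlap. For $|S|<p$ it is because $\Delta_1$ involves an end on every other regular inner unit.

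This proves (ii) if $|S|=p$. If $|S|<p$, we must still exclude a component of $\Delta(\phi)$ on $P$ that involves no coordinate of $P'$ but involves an end $x$ on $a$. Let $c$ be the unit at the other end of that line. Declare $c$ exceptional and mark $x$. For general values of the other coordinates outside $P'$, put $x$ on the component. Then $\phi$ fails to have maximal rank on all of $P'$. This contradicts (\ref{zero}) for the new data. Only finitely many kinds of new data occur, so one bound on $t$ serves for all of them.
\end{proof}

Taking $S=\emptyset$ gives the following.

\begin{corollary}\label{model}
For $t\gg0$, the map $\phi(t,\emptyset)$ is surjective if $\epsilon=1$ and injective if $\epsilon=-1$. In particular $k_{p,1}(X(t))=\max\{b,0\}$.
\end{corollary}

\section{Smoothing and applications}

It remains to see that our curves lie in the right component. We argue with the Petri map, in the spirit of Sernesi \cite{Se}. Let $g_0=h+w$ be the genus of a special carrier. Assume that $N$ is large, and put $k=N-2g_0+1$.

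The versal deformation space of a nodal pair $(X,L)$ is smooth. Let $\WW$ be the locus in it where all $N$ sections persist. It is defined by the entries of an $s\times N$ matrix. Their differentials give the obstruction map to $\operatorname{Hom}(V,H^1(L))$.

A special carrier $C$ gives a section $\eta_C$ of $\omega_X\otimes L^{-1}$ supported on $C$. The component of the obstruction along $\eta_C$ is a vector in $U$. It has three properties.
\begin{itemize}
\item It is zero for deformations that are trivial near $C$.
\item Deformations of $L$ on $C$ give exactly the span $U_C$ of $C$.
\item Smoothing a node $\nu$ between $C$ and another branch gives, modulo $U_C$, a nonzero multiple $\tau_\nu$ of the tangent direction of that branch.
\end{itemize}
For the last, write the smoothing as $zz'=t_\nu$, with $z$ a coordinate on $C$. A section $az'+\cdots$ vanishing on $C$ acquires the polar part $at_\nu/z$ on $C$. Its residue against $\eta_C$ is a nonzero multiple of $at_\nu$.

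\begin{lemma}\label{attach}
Let $(X,L)$ be a limit pair. Attach either a secant line, or a special carrier $C$ together with $k$ lines from $C$ to $X$. The result is a limit pair.
\end{lemma}

\begin{proof}
We may assume that $(X,L)$ and the attachments are general, and that $C$ is a smooth canonical curve. For a secant line the Petri map stays injective, which proves the claim.

In the second case let $s$ be the new speciality. By the Petri theorem, deformations of $L$ on $X$ account for all obstructions except those along $\eta_C$. The $g_0+k$ vectors $\tau_\nu$ lie in $U/U_C$, which has dimension $g_0+k-1$. Any $g_0+k-1$ of them form a basis, since general points and tangent vectors of $X$ impose independent conditions. So $\WW$ is smooth of codimension $Ns$, and each $t_\nu$ cuts out a smooth divisor on it.

Consider the locus where all nodes on $C$ persist and $L|_C=\omega_C$. It has codimension $2g_0+k=N+1$ in the deformation space. There $\eta_C$ persists, so only $N(s-1)$ equations of $\WW$ remain. Hence this locus meets $\WW$ in a divisor. It follows that $t_\nu=c_\nu t$ on $\WW$, with $t$ a local coordinate and the $c_\nu$ units. Along $t=0$ the $c_\nu$ give the unique relation among the $\tau_\nu$.

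Rescaling the gluing at $o\in O$ rescales $\tau_o$ alone. So, for a fixed $o_1\in O$, the ratios $c_o/c_{o_1}$ vary freely. Let $t'_\nu$ be the smoothing parameter at the other end of the line through $\nu$. The $t'_\nu$ and the moduli of the pointed curves $X$ and $C$ also vary freely on $\WW$.

The stable model has node parameters $t_o$ and $t_\nu t'_\nu$. We have shown that the moduli of the pointed curves, together with the functions
$$t_{o_1},\qquad t_o/t_{o_1}\quad(o\ne o_1),\qquad t_\nu t'_\nu/t_{o_1},$$
have independent differentials on $\WW$. Therefore $\WW$ dominates the moduli space of curves.
\end{proof}

Consider a curve consisting of $B$, inner carriers, and lines whose ends lie on $B$ or on the curves $R$ of different carriers. Call it \emph{admissible} if it is general with its incidences, at most $\mu$ lines join any two carriers, and each special carrier meets at least $k$ lines. Since $\mu>D$, the curve $X(t)$ is admissible for $t\gg0$.

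\begin{prop}\label{smooth}
An admissible curve with $\rho\ge0$ is a limit pair.
\end{prop}

\begin{proof}
Let $C$ be a special carrier. By (\ref{flex}), the far ends of the lines at $C$ specialize to general points of $B$. So the vectors $\tau_\nu$ span $U/U_C$ even after one of them is omitted. Hence every admissible curve is a smooth point of $\WW$, and no node persists on $\WW$. It thus lies on a unique component of the space of pairs with $h^0=N$, and the general member of that component is a smooth curve.

Two operations on admissible curves preserve this component. First, the union of $B$ and the ordinary carriers is nonspecial. Pointed nonspecial nodal pairs of given genus and degree form an irreducible family. So we may replace this union by $B$ with secant lines, moving all attachments to $B$. Second, if the curve stays admissible when a line is removed, we may move that line elsewhere. Indeed, both positions are limits of secant lines of a smoothing of the rest.

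After the first operation there are $sk+\rho$ lines. Choose $k$ lines at each special carrier. If $j$ lines are chosen twice, then $j+\rho$ lines are not chosen, and these may be moved.

Suppose that $j\ge2$, and that a line chosen twice joins $C$ and $C'$. Move two unchosen lines so that they join $C$ and $C'$ to $B$, and choose them instead. This lowers $j$ by one. If $j=1$, do this for $C$ only, and put $C'$ last among the carriers. Finally make all unchosen lines secant to $B$. The resulting curve is built from $B$ by the steps of Lemma \ref{attach}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose there are counterexamples $(N,s,d)$ with $N\to\infty$. We may assume that $\epsilon b\ge0$ for a fixed sign $\epsilon$.

We may also assume that $s\le N/n+1$. If $b\ge0$, this follows from (\ref{theta}) and $\rho\ge0$. If $s>\lceil N/n\rceil$, Lemma \ref{attach} gives a limit pair containing a general pair with the same $N$, speciality $\lceil N/n\rceil$ and $\rho=0$. The smaller pair has $b<0$ and $K_{p,1}\ne0$, so it is a counterexample too.

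For each $(N,s)$, let $d_*$ be the largest degree with $b\ge0$ if $\epsilon=1$, and the smallest degree with $b\le0$ if $\epsilon=-1$. The value of $\theta$ at $d_*$ lies in $\frac1n\mathbb Z\cap(-2,1)$. So we may assume that it is constant.

Consider the pairs $(N,s)$ satisfying the conditions that (\ref{data}) imposes on $(N_0,s_0)$. They form finitely many translates of the monoid generated by the vectors $(D,\sigma)$ with $0\le\sigma\le D/n$ and $\epsilon(\theta D+(p-1)\sigma)\ge0$. Indeed $n(p-1)$ divides $D$, so these vectors generate the recession cone.

Pass to a subsequence in one translate, along which each coefficient is constant or tends to infinity. Absorb the constant coefficients, and a large fixed part of the others, into $(N_0,s_0)$. Then $(N,s,d_*)$ are the invariants of $X(t)$ for fixed data and $t\gg0$. So Corollary \ref{model} applies.

If $\epsilon=-1$, add $d-d_*$ secant lines to $X(t)$. By Proposition \ref{smooth} we get a limit pair with $K_{p,1}=0$, a contradiction.

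Let $\epsilon=1$. Deleting cross lines keeps $\phi$ surjective, and so keeps $k_{p,1}=b$. It is therefore enough to obtain an admissible curve of degree at most $d$ by deleting cross lines, since we can then restore lines until the degree is $d$. Choose a constant $c$ with $\deg X^0(t)\le cN$. If $j$ cross lines are kept, the Brill--Noether number is at most $cN+j-sk$. There are three cases.

\emph{Case 1: $\rho\ge cN$.} Keep $k$ lines at each special carrier.

\emph{Case 2: $s>N/(2D)$.} Take $\lfloor N/(2Dq)\rfloor$ units whose first carrier is special. Keep all lines among these first carriers, and complete to $k$ lines at each special carrier. More than $cN$ lines serve two carriers. So the Brill--Noether number is at most $0$.

\emph{Case 3: $\rho<cN$ and $s\le N/(2D)$.} Here we use another admissible curve. Take $B$ with $s$ special carriers, $k$ lines from each carrier to $B$, and $\rho$ secant lines. Pull out each carrier on a tail of degree $D$. Create $\lfloor N/4\rfloor$ tails of degree one. Distribute evenly over them one end of each secant line, and the far ends of the $k$ lines of each carrier. Regard the latter lines as cross lines.

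Now $\deg B\ge N/4-1$, and each piece has a bounded number of attaching points. In the tensor map of at most $n$ pieces, each carrier has at most $5p\le D$ edges, and their vectors there are independent. So these maps are surjective. Proposition \ref{local} and (\ref{ext}) give $k_{p,1}=b$.

In each case Proposition \ref{smooth} gives a limit pair with $k_{p,1}=b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Np} and \ref{slope}]
The inequality of Corollary \ref{Np} says that $b\ge0$ for $p=i+1$. So it is necessary. Together with $\rho\ge0$ it forces $s\le r$. For large $r$ it then implies the same inequality for all smaller $i$. Theorem \ref{main} gives $K_{j,2}=0$ for $j\le i$. The groups of higher weight vanish in this range by \cite[Proposition 2.1]{W}.

For the invariants of Corollary \ref{slope} the inequality is an equality. So $K_{i,2}=0$ for $s\gg0$, and \cite[Theorem 1.1]{F2} applies.
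\end{proof}

\section{Appendix}

We prove Proposition \ref{linear}. The basic degeneration is modelled on the random walk by which Aldous \cite{Al} and Broder \cite{Br} generate a uniform spanning tree. An edge of the complete graph on $n$ vertices lies in such a tree with probability $2/n$.

A \emph{rooted system} has a distinguished vertex $a$, edges as before, and \emph{roots} $v\in U_c$ at the vertices $c\ne a$. Its solutions are the tuples $(G_c)\in H^A$ with $G_a=0$ that satisfy the edge equations and $\iota_vG_c=0$ for each root $v\in U_c$. If there are no roots, the solution space is $\Ker\Phi$, for any choice of $a$.

\begin{lemma}\label{open}
Let all weights be $1$, and let $|A|=n-k$ with $0\le k<n$. Put $N_c=\dim U_c$. Take $\xi_cN_c$ general roots at each $c\ne a$, and $\zeta_{cc'}N_cN_{c'}$ general edges between $c$ and $c'$. Assume that $\sum\xi_c+\sum\zeta_{cc'}=|A|-1$, so that the system is square. If the $\xi_c$ and $\zeta_{cc'}$ are rational and close to $k/n$ and $2/n$, and the $N_c$ are sufficiently divisible, then the only solution is zero.
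\end{lemma}

\begin{proof}
We use induction on $|A|$, the case $|A|=1$ being trivial. Choose a basis of $U_a$, and assign each basis vector $x$ to a vertex $c\ne a$. Give $x$ exactly $(1-\xi_c)N_c$ edges to $c$, and $\eta_cN_{c'}$ edges to each other vertex $c'$.

The system splits according to $x$. In the summand of $x$, the edges at $x$ act as roots, and they force $G_c=0$. This leaves a rooted system on $A\setminus a$ with distinguished vertex $c$. Choose $\eta_c$ to make it square. Then $\eta_c$ is close to $1/n$, and induction applies.

It remains to match the numbers of edges. For each $c$, form the vector with entry $1-\xi_c$ at $c$ and entries $\eta_c$ elsewhere. By squareness, its sum is that of the vector $(\zeta_{ac'})_{c'}$. At the central values these vectors are the vertices of a simplex with barycenter $(2/n,\dots,2/n)$. So nearby, $(\zeta_{ac'})$ is a rational convex combination of them. Assign the basis vectors in these proportions.
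\end{proof}

At the central values we call this the \emph{standard degeneration at $a$}. In it, each $x$ has $N_c/n$ edges to every $c$, and further edges to its assigned vertex. The vectors in $U_c$ of the first $N_c/n$ edges may be taken independent of $x$, since each summand is still general.

\begin{proof}[Proof of Proposition \ref{linear}(a)]
Take $k=0$. Let $\zeta=2/n+\varepsilon$ on all pairs but one, with $\varepsilon>0$ small and rational. Squareness determines the last value. Choose $D^-<D$ sufficiently divisible, with $m/(D^-)^2\le2/n+\varepsilon$. Lemma \ref{open} gives a bijective tensor map. Deleting edges or vertices preserves surjectivity.
\end{proof}

The case $k=0$ of the next lemma is Proposition \ref{linear}(b).

\begin{lemma}\label{weights}
Let $\sum j_c=n-k$ and $\dim U_c=D$. Take $kD/n$ general roots at each $c\ne a$, and $m$ general edges between each pair. Then the only solution is zero.
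\end{lemma}

\begin{proof}
We use induction on $|A|$ and may assume $|A|>1$. Put $k'=k+j_a$ and $D_1=D-k'D/n$. Split a basis of $U_a$ into \emph{cells}: for each $c\ne a$, take $D/(n-k')$ cells of size $j_c$, called $c$-cells. Give each basis vector $D/n$ edges to each vertex. Give each $c$-cell $D_1$ further general edges $(u_i,v_i)$ to $c$, with $u_i$ in the span of the cell. This uses exactly $m$ edges between $a$ and $c$.

Expand $G_c$ in the monomial basis of $\wedge^{j_a}V_a$, with coefficients $G_{c,I}$. For each $I$ these satisfy $k'D/n$ general root conditions at each $c$. So the $c$-th factor of $G_{c,I}$ lies in $\wedge^{j_c}V_{c,I}$, where $\dim V_{c,I}=D_1$.

Fix a $c$-cell and a set $I'$ of $j_a-1$ basis vectors. The further edges give
\begin{equation}\label{cell}
\sum_x\pm u_{ix}\,\iota_{v_i}G_{c,I'\cup x}=0\qquad(1\le i\le D_1),
\end{equation}
where $x$ runs over the elements of the cell outside $I'$.

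These equations force $G_{c,I'\cup x}=0$. To see this, we may specialize so that the spaces $V_{c,I'\cup x}$ coincide. Expand in the basis dual to the $v_i$. For each monomial there are at most $j_c$ unknown coefficients, and they satisfy $j_c$ general equations.

Thus $G_{c,I}=0$ whenever $I$ meets a $c$-cell. For each $I$, apply induction with such a $c$ as the distinguished vertex.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}(c)]
Suppose that all weights are $1$ and $G_0=G_a=0$. Give each basis vector of $U_0$ exactly $D/n$ edges to each vertex, and apply Lemma \ref{weights} with $k=1$.

Otherwise we may assume $|A|>1$, and we choose $c$ with $(j_0,j_c)\ne(1,1)$. The preceding proof, with $a=0$ and $k=0$, works for any direct sum $U_0$ of cells. In the proportions used there, it needs $2D/n$ edges to each vertex per dimension of $U_0$. A $c$-cell uses $D/n+D(n-j_0)/(nj_c)$ edges to $c$ per dimension.

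We replace the $c$-cells by new cells that use fewer edges to $c$. The edges to the other vertices are as before. The edges to $c$ are general, in the following numbers:
$$\begin{array}{c|c|c}
&\text{dimension}&\text{edges to }c\\\hline
j_0>j_c&1&D/j_0\\
j_0<j_c&j_c&D\\
j_0=j_c\ge2&j_c&D-1
\end{array}$$
The system is graded by the degrees in the cells. In a degree involving an old cell, specialize so that each basis vector of a new cell has at least $D/n$ edges to $c$. The preceding proof then applies.

In a degree involving only new cells, it suffices to show that $G_c=0$. Lemma \ref{weights} with $k=j_0$ then finishes the argument. If $j_0>j_c$, the edges of $j_0$ cells span $U_c$. If $j_0<j_c$, use (\ref{cell}) with $D_1=D$.

Let $j_0=j_c$. If one cell is involved, $G_c$ is killed by $D-1$ independent vectors of $U_c$. It vanishes because $j_c\ge2$. If several cells are involved, specialize the edges of one of them to its basis vectors. Each coefficient of $G_c$ then acquires a root. Apply (\ref{cell}) to a second cell, with $D_1=D-1$.

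Now increase the proportion of new cells slightly. We get a space $U'$ using strictly fewer than $2D/n$ edges per dimension to every vertex, and injectivity holds for all direct sums of copies of $U'$. For large $\kappa$, the $\kappa m$ edges suffice for a sum of copies of dimension greater than $\kappa D$. Pass to a quotient of dimension $\kappa D+1$. This preserves injectivity, since solutions pull back.
\end{proof}

For part (d), take weights $1$ and a vertex $e$. Let $T$ be the space of tuples $(G_c)_{c\in A}$, with $G_c\in\bigotimes_{c'\ne e}V_{c'}$ and $G_a=0$, that satisfy the equations not involving $U_e$. A solution of the whole system is a linear map $F:U_e\to T$ such that
$$\psi_iF(v_i)=0$$
for each edge or root $i$ at $e$. Here $v_i\in U_e$ is its vector. The map $\psi_i:T\to Z_i$ is $\iota_{u_i}(G_c-G_e)$ for an edge to $c$, and $G_e$ for a root.

For a subspace $\Lambda\subset T$ put $r_i=\dim\psi_i(\Lambda)$. In the situation of Lemma \ref{weights} there is no nonzero solution, so $\sum r_i\ge D\dim\Lambda$. Call $\Lambda$ \emph{tight} if equality holds.

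\begin{lemma}\label{stable}
In Lemma \ref{weights} with all weights $1$ and $k=0$, the only tight subspaces are $0$ and $T$. Moreover, $G_c-G_e$ maps $T$ onto $\bigotimes_{c'\ne e}V_{c'}$ for each $c\ne e$.
\end{lemma}

\begin{proof}
First allow any $k$, with $a\ne e$. Let $\Lambda$ be tight, and let $r_*$ be the dimension of its image under $G_e$. Let $I$ be any set of $D$ edges between $a$ and $e$. Their vectors form a basis of $U_a$, so $r_*\le\sum_Ir_i$.

If $I$ is replaced by one more root at $e$, there is still no nonzero solution. Indeed, a root $v$ is equivalent to the $D$ edges $(x,v)$, and such edges occur in the standard degeneration at $a$. Tightness now gives $r_*\ge\sum_Ir_i$. So all edges between $a$ and $e$ have $r_i=r_*/D$.

We claim that this number is $0$ or $\dim Z_i$. We use induction on $|A|$. For $|A|=2$ we have $\dim Z_i=1$. Otherwise make the standard degeneration at $a$, with all remaining vectors general. Then $T$ specializes to $\bigoplus_xT_x$. Using the torus of $U_a$ as well, $\Lambda$ specializes to a subspace $\bigoplus_x\Lambda_x$.

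The special system has no nonzero solution. So no $r_i$ drops, and each $\Lambda_x$ is tight. Take $x$ assigned to a vertex other than $e$. An edge from $x$ to $e$ is a root of the smaller system, so its $r_i$ is the number $r_*$ of $\Lambda_x$. The claim follows by induction.

Now let $k=0$. Any vertex other than $e$ can be the distinguished one. So the edges between $c$ and $e$ have a common value $r_c\in\{0,D^{n-2}\}$.

The standard degeneration at $e$ changes only the $v_i$. For each basis vector $x$ it gives an isomorphism $T\to\bigoplus Z_i$, where the sum is over the edges at $x$. If $x$ is assigned to $c$, these include $D$ edges to $c$. This proves the last assertion of the lemma. Tightness gives
$$\dim\Lambda=\frac Dn\sum_{c'}r_{c'}+\Bigl(D-\frac Dn\Bigr)r_c$$
for every $c$. So all the $r_c$ are equal, and $\Lambda$ is $0$ or $T$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}(d)]
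The system is square, and its determinant is nonzero by Lemma \ref{open}. In the standard degeneration at a vertex, any two prescribed edges can be placed on the same basis vector. This proves the first assertion.

For irreducibility we stratify by the image of $F$, as in Schofield's study of general representations \cite{Sc}. Fix $T$ and the $u_i$. We take them general, except that one $u_i$ may be any nonzero vector. All the $\psi_i$ are onto by Lemma \ref{stable}. The edges at $e$ form $\kappa$ sets as in that lemma, and at least $\kappa-1$ of these are general. Hence
$$\sum r_i\ge(\kappa-1)(D\dim\Lambda+1)\qquad\text{for }0\ne\Lambda\ne T.$$

Let $\mathbb V$ be the space of tuples $(v_i)$. Consider the scheme of solutions $([F],(v_i))$ in $\PP\operatorname{Hom}(U_e,T)\times\mathbb V$. The locus where $F$ has rank $\lambda<\dim T$ has dimension at most
$$\dim\mathbb V+\dim\operatorname{Gr}(\lambda,T)+D\lambda-\kappa.$$
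For large $\kappa$ this is at most $\dim\mathbb V-2$. Where $F$ is onto, the scheme is smooth of dimension $\dim\mathbb V-1$.

It follows that $\det\Phi$ has no factor depending only on the $u_i$. It also follows that over a general point of any component of $\{\det\Phi=0\}$ there is a unique $[F]$, and this $F$ is onto. The determinantal scheme is locally isomorphic to the scheme of solutions there, so it is reduced.

These properties persist when we fix general values for the edges not joining $a$ and $e$. The surjective $F$ satisfying the fixed equations form an open subset of a projective space. Over it, the remaining $u_i\ne0$ are arbitrary, and the $v_i\in\Ker(\psi_iF)$ form a vector bundle. This family is irreducible, and hence so is $\det\Phi$.
\end{proof}

\end{document}
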